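\documentclass{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cK}{{\cal K}}
\newcommand{\pf}{\par\noindent{\bf Proof:} }
\newcommand{\qed}{\hspace*{2ex}\hfill$\Box$\par\medskip}

\title{Mott's law for hopping fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Metropolis exclusion process of variable range hopping.
Particles jump between the points of a Poisson process in $\R^d$, $d\geq2$,
with random energies, and relax to the Fermi statistics. We prove Mott's law,
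with its sharp constant, for this many-particle dynamics. For a constant
density of states and a large inverse temperature $\beta$, the conductivity is
$\exp\{-(\kappa+o(1))\beta^{1/(d+1)}\}$ and the relaxation time in a large box
of size $L$ is $L^2\exp\{(\kappa+o(1))\beta^{1/(d+1)}\}$. The constant
$\kappa$ is the threshold of a percolation of particle--hole world lines. We
show that it is strictly larger than the constant of the Miller--Abrahams
resistor network, the mean-field model for which the law was previously known.
\end{abstract}

\section{From the complete graph to variable range hopping}

\subsection{Hopping fermions}

Fix a dimension $d\geq2$, an exponent $\alpha\geq0$, an inverse temperature
$\beta>0$ and a length $L>0$. The {\em sites} $i=(x_i,v_i)$, with position
$x_i$ and energy $v_i$, are the points of a Poisson process on
$\R^d\times[-1,1]$ with intensity
\begin{equation}
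  m(dx,dv):=|v|^\alpha\,dx\,dv .
\end{equation}
Each site with position in $\Lambda:=[-L,2L]\times[0,L]^{d-1}$ carries an
occupation number $\eta_i\in\{0,1\}$. The {\em Fermi statistics} is the
product measure $\mu$ with
\begin{equation}
  \mu(\eta_i=1)=p_i:=\frac{1}{1+e^{\beta v_i}} ,
\end{equation}
and its canonical version is $\nu_k:=\mu(\cdot\,|\,N=k)$, where
$N:=\sum_i\eta_i$. A particle jumps from $i$ to $j$, provided that $j$ is
empty, at rate
\begin{equation}
  r_{ij}:=\exp\{-|x_i-x_j|-\beta[v_j-v_i]^+\}.
  \label{rates}
\end{equation}
This exclusion process with site disorder is the standard model for localized
electrons in a disordered solid~\cite{MA,AHL}. It is reversible with respect
to $\mu$ and to each $\nu_k$. With $\|\cdot\|$ the norm of $L^2(\mu)$, its
Dirichlet form is
\begin{equation}
  \cE(F)=\sum_{\{i,j\}}c_{ij}\|\partial_{ij}F\|^2,
\end{equation}
where $c_{ij}:=p_i(1-p_j)r_{ij}$ and
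$\partial_{ij}F:=F|_{\eta_i=1,\eta_j=0}-F|_{\eta_i=0,\eta_j=1}$.

We measure the speed of the dynamics in two ways. The {\em relaxation time}
$t_{\rm rel}$ is the inverse of the spectral gap of the process with $k$
particles. To define the conductivity, cut $\Lambda$ into three cubes of side
$L$: the {\em left electrode}, the {\em bulk} and the {\em right electrode}.
Let $N_+$ be the number of particles in the right electrode. The
{\em conductance} and the {\em conductivity} are
\begin{equation}
  \cC:=\min_G\cE(N_++G),\qquad \sigma:=L^{2-d}\,\cC,
  \label{defC}
\end{equation}
where $G$ ranges over all functions of the occupation numbers of the bulk.
This is the Dirichlet principle for the linear response. If the electrodes are
held at equilibrium with fugacities $1$ and $e^\theta$, then stationarity at
first order in $\theta$ is the Euler equation of~(\ref{defC}), and the
stationary current is $\theta\,\cC+o(\theta)$.

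Without the term $|x_i-x_j|$, the rates~(\ref{rates}) give the Metropolis
exclusion process on the complete graph. Gaudilli\`ere and Reygner~\cite{GR}
bounded its mixing time independently of the temperature and of the energies.
They contrasted this with earlier estimates such as~\cite{Ca}, which need a
bound on $\beta\max_i|v_i|$. The theory of transport in the disordered lattice
gas~\cite{FMar,Qu} rests on estimates of the latter kind and is carried out at
fixed temperature.

Once distances matter, no bound can be independent of the temperature, and the
problem is to find the true dependence on $\beta$. Balancing the length of a
jump against its activation energy, Mott~\cite{Mo} predicted that $-\ln\sigma$
is proportional to $\beta^{1/(d+1)}$ when $\alpha=0$. For general $\alpha$ the
corresponding scale is
\begin{equation}
  \zeta:=\beta^{(\alpha+1)/\Delta},\qquad \Delta:=d+\alpha+1 .
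\end{equation}
We will prove this prediction and identify the constant.

\subsection{The height of a walk}

At zero temperature the sites with positive energy are empty and the others
are full. To send a charge through an empty site, one fills it and then
empties it. A full site has to be emptied first and refilled afterwards. The
jumps along a path are therefore not made in their spatial order, and several
sites may be out of their ground state at the same time. The next definition
records the resulting cost.

For two points $i,j$ of $\R^d\times\R$, set
\begin{equation}
  h(i,j):=|x_i-x_j|+\frac{|v_i|+|v_j|+|v_i-v_j|}{2}.
\end{equation}
The second term is $\max(|v_i|,|v_j|)$ if the energies have the same sign, and
$|v_i|+|v_j|$ otherwise. A {\em walk} is a sequence $(i_0,\dots,i_n)$ of sites
in which consecutive sites are distinct. Its {\em inner} sites are
$i_1,\dots,i_{n-1}$. Distances between sites always refer to their positions.

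\begin{dfn}
A {\em schedule} of a walk gives distinct times $\tau_1,\dots,\tau_n$ to its
steps $i_{a-1}\to i_a$, subject to two conditions. Writing $I_a$ for the open
interval between $\tau_a$ and $\tau_{a+1}$, $0<a<n$, we require that
\begin{itemize}
\item $\tau_{a+1}-\tau_a$ has the sign of $v_{i_a}$;
\item $I_a\cap I_b=\emptyset$ whenever $a\neq b$ and $i_a=i_b$.
\end{itemize}
The {\em height} of the walk is the minimum over its schedules of
\begin{equation}
  \max_{1\leq a\leq n}\Big(h(i_{a-1},i_a)+\sum_{b:\ \tau_a\in I_b}|v_{i_b}|\Big).
  \label{height}
\end{equation}
It is $+\infty$ if there is no schedule, and $|v_{i_0}|$ if $n=0$.
A {\em $t$-walk} is a walk of height at most $t$.
\end{dfn}

Consider the Poisson process with intensity $m$ on the whole of
$\R^d\times\R$. We say that a family of walks {\em percolates} if, with
positive probability, some site is joined by walks of the family to
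arbitrarily distant sites. We set
\begin{eqnarray}
  \kappa&:=&\inf\{t:\ \mbox{the $t$-walks percolate}\},\\
  \kappa_0&:=&\inf\{t:\ \mbox{the walks with $h\leq t$ at every step percolate}\}.
\end{eqnarray}
Both numbers depend only on $d$ and $\alpha$.

\subsection{Mott's law}

\begin{thm}\label{thm1}
If $\beta\to\infty$ and $L/\zeta\to\infty$, with no other relation between
$\beta$ and $L$, then
\begin{equation}
  \frac{\ln\sigma}{\zeta}\longrightarrow-\kappa\qquad\mbox{in probability.}
\end{equation}
\end{thm}
\pf see Section~\ref{PT1}.

\medskip
The same constant governs the convergence to the canonical Fermi statistics.

\begin{thm}\label{thm2}
Given the sites, let the number $k$ of particles have the law of $N$ under
$\mu$. Then, for every $\epsilon>0$,
\begin{equation}
  \lim_{\beta\to\infty}\limsup_{L\to\infty}
  \PP\left(\Big|\frac{1}{\zeta}\ln\frac{t_{\rm rel}}{L^2}-\kappa\Big|>\epsilon\right)=0 .
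\end{equation}
\end{thm}
\pf see Section~\ref{PT2}.

\medskip
The earlier rigorous results on Mott's law concern a mean-field approximation.
If $G$ is restricted to linear functions in~(\ref{defC}), one obtains the
resistor network of Miller and Abrahams~\cite{MA}, with conductances $c_{ij}$.
Ambegaokar, Halperin and Langer~\cite{AHL} argued that its conductivity decays
at the rate $\kappa_0$. For the associated one-particle random walk, bounds
with Mott's exponent were proved by Faggionato, Schulz-Baldes and
Spehner~\cite{FSS} and by Faggionato and Mathieu~\cite{FMat}. Caputo and
Faggionato~\cite{CF} studied the mixing time of such a walk. The sharp rate
for the mean-field models is due to Faggionato~\cite{Fa}, together with the
percolation estimates of~\cite{FM1,FM2,FH}.

The network bounds $\sigma$ from above, but gives no bound from below. To our
knowledge, even a lower bound with Mott's exponent was not available for the
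exclusion process.

\subsection{The resistor network has a different constant}

\begin{thm}\label{thm3}
For all $d\geq2$ and $\alpha\geq0$,
\begin{equation}
  0<\kappa_0<\kappa\leq2^{1/\Delta}\kappa_0<\infty .
\end{equation}
\end{thm}
\pf see Section~\ref{PT3}.

\medskip
The mean-field approximation thus overestimates the conductivity by a factor
that is exponential on Mott's scale. For $\alpha=0$ the law is usually written
$\sigma\approx\exp\{-(T_0/T)^{1/(d+1)}\}$ with $T=1/\beta$.
Theorem~\ref{thm3} says that the true $T_0$ is strictly larger than its
network value, and at most twice that value.

Physicists have long known that correlations between occupation numbers can
invalidate the network. See Richards~\cite{Ri} for a chain with two
alternating energies, and Shumilin and Beltukov~\cite{SB} for disordered
systems. Theorems~\ref{thm1} and~\ref{thm3} determine the effect of these
correlations on the exponential scale.

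\subsection{Last remarks}

The proofs rest on one observation. In the manner of Stueckelberg and Feynman,
one can read a hole as a particle moving backward in time. A trajectory of the
exclusion process then splits into world lines, and any family of these lines
is again a trajectory, of lower energy. The many-particle problem thereby
reduces to single walks.

The resulting percolation is not transitive: the concatenation of two
$t$-walks need not be a $t$-walk. We adapt to it the decision tree method of
Duminil-Copin, Raoufi and Tassion~\cite{DRT,DRT2}, the renormalization of
Grimmett and Marstrand~\cite{GM}, and the enhancement method of Aizenman and
Grimmett~\cite{AG}. The first two were applied to the network
in~\cite{FM1,FM2}. We also use the moving particle lemma of Quastel and Yau
(see~\cite{Qu}) and a coupling in the spirit of~\cite{GR}.

We do not determine the subexponential prefactors, nor the mixing time in
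total variation. The particles interact through exclusion only, so Coulomb
forces are not covered.

\section{Proof of Theorem 1}\label{PT1}

\subsection{Change of scale and first properties}\label{scale}

The map $(x,v)\mapsto(x/\zeta,\beta v/\zeta)$ preserves $m$. After this change
of variables the energies satisfy $|v|\leq\beta/\zeta$, a bound that tends to
infinity. Call a site {\em excited} if it is occupied and $v_i>0$, or empty
and $v_i<0$. Under $\mu$ the sites are excited independently, with
probabilities $1/(1+e^{\zeta|v_i|})$, and
\begin{equation}
  c_{ij}=\frac{e^{-\zeta h(i,j)}}{(1+e^{-\zeta|v_i|})(1+e^{-\zeta|v_j|})} .
  \label{cij}
\end{equation}
For a set $A$ of sites we write $H(A):=\sum_{i\in A}|v_i|$.

\smallskip\noindent
{\bf N.B.} {\em We use these variables in all the proofs and write $L$ for
$L/\zeta$. This only changes $\sigma$ and $t_{\rm rel}/L^2$ by powers of
$\zeta$. Constants $c,C$ may depend on $d$, $\alpha$ and the auxiliary
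parameters fixed so far, but never on $\zeta$ or $L$. Balls $B(x,r)$ are open,
and a cell is a cube of the unit grid.}

\begin{lmm}\label{basic}
\begin{itemize}
\item[(i)] The sub-walks and the reverse of a $t$-walk are $t$-walks. Its
  sites satisfy $|v|\leq t$ and its steps have length at most $t$.
\item[(ii)] Let a $t$-walk lead from $i$ to $j$ and let $f$ be a site outside
  it. Then the walk stopped at its first visit to $j$ and followed by $f$ has
  height at most $t+|x_j-x_f|+|v_f|$.
\item[(iii)] If $v_{i_1}v_{i_2}<0$, the height of $(i_0,i_1,i_2,i_3)$ is at
  least
  \[\min\{h(i_0,i_1)+|v_{i_2}|,\ h(i_2,i_3)+|v_{i_1}|\}.\]
\item[(iv)] The height of a self-avoiding walk with positive energies is the
  largest value of $h$ along it.
\end{itemize}
\end{lmm}
\pf For (i), restrict the schedule or reverse time.

For (ii), let $j=i_n$ be the first visit. We have
$h(j,f)\leq|v_j|+|x_j-x_f|+|v_f|$, which settles the case $n=0$. Otherwise
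give the new step a time very close to $\tau_n$, on the side prescribed by the
sign of $v_j$. The old steps keep their costs. The intervals containing the
new time are those containing $\tau_n$, and possibly $I_{n-1}$. The latter
occurs only if $v_{i_{n-1}}v_j<0$, and then
$h(i_{n-1},j)\geq|v_{i_{n-1}}|+|v_j|$. In all cases $h(i_{n-1},j)\geq|v_j|$,
and (ii) follows.

In (iii), $\tau_1$ and $\tau_3$ lie on the same side of $\tau_2$, so that
$\tau_1\in I_2$ or $\tau_3\in I_1$. In (iv) the times increase and the sums
in~(\ref{height}) are empty.\qed

A dilation of $\R^d\times\R$ by $s$ multiplies heights by $s$ and intensities
by $s^{-\Delta}$. Hence, at intensity $\lambda m$, the $t$-walks percolate if
$\lambda^{1/\Delta}t>\kappa$ and do not if $\lambda^{1/\Delta}t<\kappa$. The
same holds for $\kappa_0$.

Clearly $\kappa_0\leq\kappa$. Counting paths gives $\kappa_0>0$. We have
$\kappa_0<\infty$ because two sites with energies in $(0,t/2)$ and at distance
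at most $t/2$ satisfy $h\leq t$, and this geometric graph percolates for large
$t$. Finally, the map $v\mapsto|v|$ does not increase $h$ and produces the
positive half of a process with intensity $2m$. By (iv) we get
$\kappa\leq2^{1/\Delta}\kappa_0$.

\subsection{The subcritical phase}\label{sub}

We use the Mecke formula, the Harris inequality and the Russo formula for
Poisson processes~\cite{LP}. Fix $t$ and keep only the sites with $|v|\leq t$,
at intensity $\lambda m$. Let $\cA$ be an increasing event that depends on a
bounded region. A site is {\em pivotal} if $\cA$ holds but fails once that
site is removed. For $U\subset\R^d$, let $\Pi(U)$ be the number of pivotal
sites in $U$. Let $\cD(U)$ be the event that $\cA$ holds but fails once all
the sites of $U$ are removed. Then
\begin{equation}
  \lambda\,\partial_\lambda\PP(\cA)=\EE\,\Pi(\R^d),\qquad
  \PP(\cD(U))\leq e^{\lambda m(U\times[-t,t])}\,\EE\,\Pi(U).
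  \label{russo}
\end{equation}
The identity is the Russo formula. For the inequality, let $\omega_U$ be the
set of sites in $U$. On $\cD(U)$, replacing $\omega_U$ by a minimal subset
that preserves $\cA$ gives a configuration with $\Pi(U)\geq1$. One concludes
with the formula
$\EE\sum_{S\subset\omega_U}g(S)=e^{\lambda m(U\times[-t,t])}\EE\,g(\omega_U)$.

Let $a:=t+\sqrt d$ and let $\theta_n(\lambda)$ be the probability that a
$t$-walk joins $B(0,a)$ to the complement of $B(0,n)$.

\begin{prp}\label{sharp}
If $\lambda^{1/\Delta}t<\kappa$, then $\theta_n(\lambda)\leq Ce^{-cn}$. If
$\lambda^{1/\Delta}t<\kappa_0$, the same holds for the walks with $h\leq t$ at
every step.
\end{prp}
\pf We use only Lemma~\ref{basic}(i), which holds for both families, and two
published results.

The first is the OSSS inequality~\cite{OSSS}, in the form used in~\cite{DRT2}.
If an algorithm determines $\cA$ by revealing independent coordinates $Q$,
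then $\PP(\cA)(1-\PP(\cA))\leq\sum_Q\delta_Q\,{\rm Inf}_Q$. Here $\delta_Q$ is
the probability that $Q$ is revealed, and ${\rm Inf}_Q$ is the probability
that resampling $Q$ changes the outcome.

The second is~\cite[Lemma 3.1]{DRT}. Suppose that a convergent, uniformly
bounded sequence of nonnegative increasing differentiable functions on a
compact interval satisfies
\begin{equation}
  \theta_n'\geq c\,\frac{n}{\theta_0+\dots+\theta_{n-1}}\,\theta_n .
  \label{drt}
\end{equation}
Then there is $\lambda_1$ such that $\theta_n(\lambda)$ decays exponentially
for $\lambda<\lambda_1$ and has a positive limit for $\lambda>\lambda_1$.

Under our hypothesis there is no percolation at slightly larger intensities.
It is therefore enough to prove~(\ref{drt}) on compact subsets of
$(0,\infty)$. The coordinates are the contents of the cells meeting
$B(0,n+a)$. Pick $s$ uniformly in $\{1,\dots,n\}$ and reveal the cells that
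meet the shell $\{x:||x|-s|\leq a\}$. Then keep revealing the cells within
distance $t$ of a site joined to the shell by a $t$-walk of revealed sites.

A walk realizing the event has a site in the shell. By Lemma~\ref{basic}(i) it
is entirely revealed, so the algorithm determines the event. A cell with
center $y$ and $||y|-s|\geq2a$ is revealed with probability at most
$\theta_{\lfloor||y|-s|-a\rfloor}$. Since $\theta_0\geq c$, averaging over $s$
gives $\delta_Q\leq C(\theta_0+\dots+\theta_{n-1})/n$. Moreover
${\rm Inf}_Q\leq2\PP(\cD(Q))$, so that $\sum_Q{\rm Inf}_Q\leq C\theta_n'$
by~(\ref{russo}). Finally $1-\theta_n\geq c$, because $B(0,a)$ may be
empty.\qed

\subsection{World lines}

We identify a configuration of the bulk with its set $A$ of excited sites. A
{\em trajectory} is a finite sequence of jumps, made at distinct times from a
given $A$. The exclusion rule is respected in the bulk, while an electrode
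site may always emit or absorb a particle. A {\em period} is a maximal time
interval during which a given bulk site is excited.

At a site with $v>0$, a period opens with an incoming jump and closes with an
outgoing one. At a site with $v<0$ the order is reversed. When a period is
bounded by two jumps, we call the outgoing jump the {\em successor} of the
incoming one. Each jump has at most one successor and at most one predecessor.
The jumps are thus partitioned into cycles and paths, which we call
{\em world lines}. Each period belongs to the world line of the jumps that
bound it. A period bounded by no jump is a world line by itself.

\begin{lmm}\label{lines}
\begin{itemize}
\item[(i)] A world line that is not a cycle is a walk. The times of its jumps
  form a schedule whose intervals $I_a$ are periods. Each of its ends is an
  electrode site, or carries a period that reaches the initial or the final
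  time.
\item[(ii)] Any family of world lines is itself a trajectory, whose periods
  are those of the family.
\end{itemize}
\end{lmm}
\pf Part (i) follows from the construction, since the periods of a given site
are disjoint. For (ii), consider a retained jump and a bulk site that it
involves. If the jump opens a period there, the site must be unexcited just
before. This was true and remains true when periods are deleted. If the jump
closes a period, the site must be excited just before. This remains true
because that period is retained with the jump.\qed

A world line is {\em rooted} if one of its periods reaches the initial time.
There are at most $|A|$ rooted lines. To {\em prune} a trajectory is to keep
only those. Pruning preserves the initial configuration and can only remove
excited sites from the later ones.

\subsection{Upper bound on the conductance}

Fix $0<t<\kappa$ and cut $\R^d$ into {\em blocks}, cubes of side $R\geq t$. A
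block is {\em bad} if a $t$-walk starts in it and reaches distance more than
$R$ from its first site. This depends only on the sites within distance $2R$
of the block. {\em Clusters} of blocks are formed by joining blocks at
distance at most $8R$.

By Proposition~\ref{sharp}, a block is bad with probability at most
$CR^de^{-cR}$. Under the joint law of the sites and of $\eta$, the excited
sites form a Poisson process with intensity at most $e^{-\zeta|v|}m$. We fix
$R$ large and then take $\zeta$ large. The blocks that are bad or contain an
excited site then form a field of small density, whose range of dependence is
a bounded number of blocks. By counting connected sets, the sizes of its
clusters have exponential tails, uniformly in $\zeta$. In particular the event
${\cal G}$ that no cluster of bad blocks meets both electrodes has probability
tending to one. We work on ${\cal G}$, with $L>2R$.

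For a jump $i\to j$, let $W_{ij}$ be the sum of $|v_l|$ over the excited bulk
sites $l\neq i,j$ within distance $3R$ of $i$ or $j$. The jump is {\em easy}
if
\begin{equation}
  h(i,j)+W_{ij}\leq t .
\end{equation}
A trajectory is easy if all its jumps are. This property is preserved by time
reversal and by deletion of world lines.

\begin{lmm}\label{confine}
In an easy trajectory, a world line that is not a cycle either has diameter at
most $2R$ or has all its sites in bad blocks.
\end{lmm}
\pf Suppose that the diameter exceeds $2R$ and let $i$ be a site of the line.
In one of the two directions, the line reaches distance more than $R$ from
$i$. Stop it there. The resulting sub-walk has diameter at most $3R$. At each
of its steps, the sites in the sum~(\ref{height}) are distinct, excited and
not involved in the jump, so they are all counted in $W$. The sub-walk is
therefore a $t$-walk, and the block of $i$ is bad.\qed

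Let $\phi$ be the function equal to $0$ on the left electrode, to $1$ on the
right one, and affine in the bulk. The {\em work} of a trajectory is the sum
of $\phi(x_j)-\phi(x_i)$ over its jumps $i\to j$. Let $\rho(A)$ minimize $H$
among the configurations reachable from $A$ by an easy trajectory. Almost
surely this minimizer is unique. Let $G(A)$ be the work of an easy trajectory
from $A$ to $\rho(A)$.

\begin{lmm}\label{relax}
The number $G(A)$ does not depend on the trajectory. Consider any set of
blocks that contains the bad blocks and those meeting $A$. With $\cK$ running
over its clusters,
\begin{equation}
  G(A)=\sum_\cK G(A\cap\cK),\qquad
  |G(A\cap\cK)|\leq\frac{C}{L}\,|\cK|\,|A\cap\cK|,
\end{equation}
where $|\cK|$ is the number of blocks of $\cK$.
\end{lmm}
\pf Take an easy trajectory that returns to its initial configuration $A$, and
repeat it $n$ times. Cycles do no work. By Lemma~\ref{confine} and ${\cal G}$,
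a world line with both ends in the electrodes has them in the same electrode,
so it does no work either. There are at most $2|A|$ other lines, each with
work at most one in absolute value. As $n$ is arbitrary, the original
trajectory does no work. This proves the first claim.

By Lemma~\ref{confine}, a line rooted in $\cK$ stays within distance $2R$ of
$\cK$. Lines rooted in different clusters thus stay more than $4R$ apart. Take
an easy trajectory from $A$ to $\rho(A)$ and prune it. By minimality it still
ends at $\rho(A)$. It splits into easy trajectories started from the sets
$A\cap\cK$, so that $H(\rho(A))\geq\sum_\cK H(\rho(A\cap\cK))$.

Conversely, take pruned easy trajectories from each $A\cap\cK$ to
$\rho(A\cap\cK)$. Run one after the other, they form an easy trajectory from
$A$. By the last inequality it ends at $\rho(A)$, which proves additivity. The
trajectory from $A\cap\cK$ has at most $|A\cap\cK|$ world lines, each of
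diameter at most $C|\cK|$, and $\phi$ is $1/L$-Lipschitz. This gives the
bound.\qed

The function
\begin{equation}
  F(\eta):=\sum_i\phi(x_i)\eta_i+G(A)
\end{equation}
is admissible in~(\ref{defC}) and is unchanged by easy jumps. For a general
pair $i,j$, apply Lemma~\ref{relax} before and after the jump, with the
following set of blocks: the bad ones, those containing an excited bulk site,
and those within distance $2R$ of $i$ or $j$. Let $\cK_{ij}$ be the union of
the clusters of $i$ and $j$. Let $X_{ij}$ be $|\cK_{ij}|$ times two plus the
number of its excited bulk sites other than $i,j$, that is
$X_{ij}:=|\cK_{ij}|\,(2+|A\cap\cK_{ij}\setminus\{i,j\}|)$. The other clusters
cancel in $\partial_{ij}F$. Since $\partial_{ij}F=0$ when the jump is easy, we
get for any fixed $\theta\in(0,1)$
\begin{equation}
  (\partial_{ij}F)^2\leq CL^{-2}(1+|x_i-x_j|)^2\,X_{ij}^2\,
  e^{\theta\zeta(h(i,j)+W_{ij}-t)} .
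  \label{gradF}
\end{equation}

We average with the Mecke formula. Neither $X_{ij}$ nor $W_{ij}$ depends on
the presence of $i$ and $j$ in the process. Every moment of $X_{ij}$ is
bounded, by the exponential tail of the clusters and the Cauchy--Schwarz
inequality. For $\theta<\theta'<1$,
\[
  \EE\,\mu\big(e^{\theta'\zeta W_{ij}}\big)\leq
  \exp\Big\{CR^d\int e^{-(1-\theta')\zeta|v|}|v|^\alpha dv\Big\}\leq C .
\]
H\"older's inequality, (\ref{cij}) and~(\ref{gradF}) now give
\begin{eqnarray*}
  \EE[\cC;{\cal G}]&\leq&\frac{Ce^{-\theta\zeta t}}{L^2}
  \iint_{x_i\in\Lambda}(1+|x_i-x_j|)^2e^{-(1-\theta)\zeta h(i,j)}\,m(di)\,m(dj)\\
  &\leq&CL^{d-2}e^{-\theta\zeta t}.
\end{eqnarray*}
By Markov's inequality, $\sigma\leq\zeta e^{-\theta\zeta t}$ with probability
tending to one. Since $\theta t$ can be arbitrarily close to $\kappa$, the
upper bound of Theorem~\ref{thm1} is proved.

\subsection{Relays and bridges}\label{bridges}

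Fix $t>\kappa$, $0<\delta<t/2$, and $\lambda<1$ with
$\lambda^{1/\Delta}t>\kappa$. Split the sites into two independent processes,
with intensities $\lambda m$ and $(1-\lambda)m$. The sites of the first with
$|v|\leq t$ are called {\em ordinary}. The sites of the second with
$0<v<\delta$ are called {\em relays}. In this subsection all $t$-walks are
made of ordinary sites.

Let $\Gamma$ be a box with one side of length $\ell$ and the others of length
$w\leq\ell$. Given $R$, two relays are {\em linked} if they are joined by a
$(t+4\delta)$-walk in $\Gamma$, of diameter at most $7R$, whose inner sites
are ordinary. A {\em bridge} is a sequence of distinct relays of $\Gamma$,
consecutive ones being linked, that starts and ends within distance $10R$ of
the two end faces of $\Gamma$.

\begin{prp}\label{many}
There are $R,c,C$ such that, for $\ell\geq w\geq C$, the box $\Gamma$ contains
$cw^{d-1}$ disjoint bridges with probability at least $1-C\ell e^{-cw}$.
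\end{prp}
\pf {\em Step 1: reduction to one bridge.} The box contains $cw^{d-2}$
disjoint slabs of size $\ell\times w\times(8R)^{d-2}$. Keep each relay with
probability $1/2$. We will show that the kept relays of a slab form a bridge
with probability at least $1-C\ell e^{-cw}$.

This is enough, by an argument from~\cite{ACCFR}. If the slab has at most $n$
disjoint bridges, then by Menger's theorem some set of at most $n$ relays
meets all of them. These relays are all discarded with probability at least
$2^{-n}$. The event therefore has probability at most $2^nC\ell e^{-cw}$. We
take $n$ to be a small multiple of $w$ and add up the slabs.

\smallskip
{\em Step 2: aiming at a ball.} Let $\epsilon>0$ and $r_0:=2t+2\sqrt d$. We
claim that there is $r\geq r_0$ with the following property. If $R\geq100r$
and $3R/4\leq|x-z|\leq5R/4$, then with probability at least $1-\epsilon$ a
$t$-walk in $B(z,3R)$ joins $B(x,r)$ to $B(z,R/8)$.

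By ergodicity, the probability that $t$-walks from $B(x,r)$ go arbitrarily far
tends to one as $r\to\infty$. Stop such a walk when it first leaves
$B(x,|x-z|)$. It ends in a shell of width $t$. This shell is covered by a
number, depending only on $d$, of images of $B(z,R/8)$ under rotations about
$x$. The claim follows from isotropy and the Harris inequality.

\smallskip
{\em Step 3: an exploration.} Place in the slab a planar grid of {\em nodes}
$z$, with mesh $R$ and at least $cw$ rows. We ask that the balls $B(z,4R)$ lie
in the slab and that the extreme columns lie within $5R$ of the end faces. The
{\em core} of $z$ is $B(z,R/4)$.

Attach to each node two independent {\em layers}, Poisson processes of relays
in $B(z,4R)$ with $1/400$ of the relay intensity. No point lies in more than
$81$ of these balls, so the layers can be realized inside the set of kept
relays. A layer {\em covers} a ball if every point of the ball is within
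distance $\delta$ of one of its relays.

We build a set of {\em anchors}. To {\em grow} it around $z$ is to apply the
following rules as long as possible.
\begin{itemize}
\item Reveal the ordinary sites of each cell within distance $t$ of an anchor.
\item An ordinary site becomes an anchor if it ends a $t$-walk of revealed
  sites in $B(z,3R)$ that starts within $\delta$ of an anchored relay.
\item A relay of a layer already revealed becomes an anchor if it is within
  $\delta$ of an ordinary anchor or within $2\delta$ of an anchored relay.
\end{itemize}
By Lemma~\ref{basic}(ii), used at both ends, each newly anchored relay is
linked to an earlier one. When the growth stops, every $t$-walk in $B(z,3R)$
that starts within $\delta$ of an anchored relay consists of anchors, by
induction along the walk. Likewise, if a revealed layer covers a ball
containing an anchor, its relays within $\delta$ of that ball are anchors.

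We now test the nodes, each at most once. A node of the first column
{\em succeeds} if its first layer covers a ball of radius $r$ centered in its
core. The relays of that layer within $\delta$ of one such ball are then
declared to be anchors, and we grow.

After the first column, as long as an untested node $z$ has a successful
neighbor, we test it. We reveal its first layer and grow around $z$. Then we
reveal its second layer and grow again. The node {\em succeeds} if the second
layer covers a ball of radius $r$ centered at an anchor in its core. A success
in the last column produces a bridge.

\smallskip
{\em Step 4: a test fails with conditional probability at most $1/20$.}
Consider a node $z$ outside the first column, and condition on all that was
revealed before its test. Let $Z$ be the union of the revealed cells. It
contains a ball $B(x,r)$ with $x$ in the core of a neighbor of $z$. Outside
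$Z$ the ordinary sites still form a Poisson process. Let $Z^+$ be the union of
the cells within distance $t$ of $Z$, and let $T:=B(z,R/8)$.

We first show that, with high probability, there is an anchor within $r_0$ of
$T$ after the first growth. This is clear if $Z^+$ meets $T$. Otherwise, call
a cell of $Z^+\setminus Z$ a {\em contact} if it is within distance $t$ of a
site from which a $t$-walk in $B(z,3R)\setminus Z^+$ leads to $T$. The
contacts depend only on the sites outside $Z^+$.

Fill $Z$ with a fresh Poisson process. A $t$-walk in $B(z,3R)$ from $Z$ to $T$
makes its last visit to $Z^+$ in a contact, so there is no such walk if all
the contacts are empty. By Step 2, for any $K$, the probability of having
fewer than $K$ contacts is at most $\epsilon e^{CK}$.

The ball of radius $r_0$ about the center of a contact contains an anchor, and
also the first site of a $t$-walk to $T$. If the first layer covers this ball,
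the growth produces an anchor in $T$. Among $K$ contacts, $cK$ are far enough
apart for these covering events to be independent. So with probability at
least $1-\epsilon e^{CK}-e^{-cK}$ there is an anchor within $r_0$ of $T$. Here
$c$ and $C$ do not depend on $r$ or $R$.

This anchor is joined to an initial anchor, which lies outside the core of
$z$, by a sequence of anchors with gaps at most $t$. The core thus contains
$\lfloor R/(100r)\rfloor$ anchors at mutual distances at least $3r$. The
second layer covers the balls of radius $r$ around them independently, each
with a probability $c_r>0$ that does not depend on $R$. The test fails with
probability at most
\[
  \epsilon e^{CK}+e^{-cK}+(1-c_r)^{\lfloor R/(100r)\rfloor}.
\]
The last term also bounds the probability of failure in the first column. We
choose $K$, then $\epsilon$ and $r$, and finally $R$, to make the sum at most
$1/20$.

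\smallskip
{\em Step 5: conclusion.} If no node of the last column succeeds, every
left-right path of nodes contains a node whose test failed. By planar duality,
the failed nodes contain a top-bottom path with diagonal steps allowed. Any
$n$ given nodes all fail with probability at most $20^{-n}$. Summing over
paths gives the bound $C\ell\sum_{n\geq cw}(8/20)^n$.\qed

\subsection{Lower bound on the conductance}

A walk may be obstructed by sites that are already excited. The next lemma
shows that these obstructions do not raise its cost.

\begin{lmm}\label{transfer}
Let $a\neq b$ be joined by a walk of height at most $u$, and let $S$ be the
set of its sites. Then, for every $F$,
\begin{equation}
  \|\partial_{ab}F\|^2\leq8^{|S|}e^{\zeta(u+|v_a|+|v_b|)}
  \sum_{\{i,j\}\subset S}c_{ij}\|\partial_{ij}F\|^2 .
\end{equation}
\end{lmm}
\pf Fix the occupation numbers outside $S$. Start with $a$ occupied and $b$
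empty, and let $A$ be the set of excited sites of $S\setminus\{a,b\}$. This
set has probability at most $e^{-\zeta H(A)}$. Cut the walk at its visits to
$A^*:=A\cup\{a,b\}$ and erase loops. We obtain distinct sites
$a=k_0,\dots,k_s=b$ of $A^*$. Consecutive ones are joined by sub-walks whose
inner sites avoid $A^*$.

If $k_{l-1}$ is occupied and $k_l$ is empty, we can make the jumps of the
$l$-th sub-walk in the order of its schedule. This moves a particle from
$k_{l-1}$ to $k_l$ and restores the inner sites. Order these $s$ operations so
that the $l$-th precedes the $(l+1)$-th exactly when $k_l$ is initially empty.
Each of them is then possible at its turn, and their total effect is to move
one particle from $a$ to $b$.

At any time the excited sites of $S$ lie in $A^*$ or come from the current
schedule. By~(\ref{cij}), each jump therefore has weight at least
\[
  2^{-|S|}e^{-\zeta(u+H(A)+|v_a|+|v_b|)}
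\]
in the Dirichlet form. Erase the loops of this path of configurations, so that
it has at most $2^{|S|}$ steps. We conclude by applying the Cauchy--Schwarz
inequality and summing over the at most $2^{|S|}$ sets $A$.\qed

The next statement is a form of the moving particle lemma of Quastel and
Yau~\cite{Qu}. We write $\chi_i:=p_i(1-p_i)$.

\begin{lmm}\label{mpl}
Let $a_0,\dots,a_n$ be distinct sites. If $\zeta v_{a_1},\dots,\zeta
v_{a_{n-1}}$ lie in an interval $[b,b+K]$, then
\begin{equation}
  \sqrt{\chi_{a_0}\chi_{a_n}}\,\|\partial_{a_0a_n}F\|
  \leq e^K\sum_{l=1}^n\|\partial_{a_{l-1}a_l}F\| .
\end{equation}
\end{lmm}
\pf For three sites $i,j,l$ and $s\in\{0,1\}$, one checks that
\[
  \partial_{il}F|_{\eta_j=s}
  =\partial_{ij}F|_{\eta_l=s}+\partial_{jl}F|_{\eta_i=s}.
\]
So $\|\partial_{il}F\|\leq\|\partial_{ij}F\|+\|\partial_{jl}F\|$ when the
three sites have the same energy.

Let $\|\cdot\|_u$ be the norm obtained by replacing $\zeta v_{a_0}$ and
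$\zeta v_{a_n}$ with $b+u$. This does not affect $\|\partial_{a_0a_n}F\|$. We
claim that, if $u\geq0$ and $b+u\geq\zeta v_{a_l}$ for $0<l<n$, then
\[
  \|\partial_{a_0a_n}F\|\leq e^u\sum_{l=1}^n\|\partial_{a_{l-1}a_l}F\|_u .
\]
This is clear for $n=1$. For $n\geq2$, let $a_j$ be an inner site of maximal
energy, with $\zeta v_{a_j}=b+u'$. Apply the triangle inequality to
$a_0,a_j,a_n$ in the norm $\|\cdot\|_{u'}$, and then the induction hypothesis
to both halves. This gives the claim for $u'$. It follows for $u$, because
$\|\cdot\|_{u'}\leq e^{u-u'}\|\cdot\|_u$. Finally take $u=K$ and use
$\|\cdot\|_K\leq(\chi_{a_0}\chi_{a_n})^{-1/2}\|\cdot\|$.\qed

For a cell $Q$, let $S_Q$ be the set of sites of $\Lambda$ with
$|v|\leq t+4\delta$ within distance $7R$ of $Q$. Set
\[
  Y_Q:=|S_Q|^2\,8^{|S_Q|},\qquad
  \cE_Q:=\sum_{\{i,j\}\subset S_Q}c_{ij}\|\partial_{ij}F\|^2 .
\]
The $Y_Q$ have bounded moments of all orders and a bounded range of
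dependence. Also $\sum_Q\cE_Q\leq C\cE(F)$.

Define the {\em length} of a bridge as the sum of $\|\partial_{ab}F\|$ over
its links. Suppose that a box $\Gamma\subset\Lambda$ contains $cw^{d-1}$
disjoint bridges and that $\sum_QY_Q\leq C\ell w^{d-1}$, the sum being over
the cells that meet $\Gamma$. At most $|S_Q|$ links of these bridges start in
$Q$. By Lemma~\ref{transfer}, their total length is at most
$e^{\zeta(t+6\delta)/2}\sum_Q(Y_Q\cE_Q)^{1/2}$. By the Cauchy--Schwarz
inequality, the shortest bridge satisfies
\begin{equation}
  ({\rm length})^2\leq Ce^{\zeta(t+6\delta)}\,\ell\,w^{1-d}
  \sum_{Q\cap\Gamma\neq\emptyset}\cE_Q .
  \label{best}
\end{equation}

Take $\Gamma=\Lambda$. Both assumptions hold with probability tending to one.
If $F=N_++G$, the two ends $a_0,a_n$ of a bridge lie in opposite electrodes,
so that $\|\partial_{a_0a_n}F\|=1$. Relays satisfy
$\chi\geq e^{-\zeta\delta}/4$. Lemma~\ref{mpl} with $K=\zeta\delta$ then shows
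that every bridge has length at least $e^{-2\zeta\delta}/4$.
By~(\ref{best}),
\[
  \cE(F)\geq c\,L^{d-2}e^{-\zeta(t+10\delta)} .
\]
Since $t>\kappa$ and $\delta>0$ are arbitrary, Theorem~\ref{thm1} is
proved.\qed

\section{Proof of Theorem 2}\label{PT2}

In this section $\beta$ is large and fixed, and $L\to\infty$. Let $n$ be the
number of sites in $\Lambda$, and $k_0$ the number of those with negative
energy. Set $n_0:=\lfloor c\,\zeta^{-\alpha-1}L^d\rfloor$ with $c$ small. With
probability tending to one, the following hold.
\begin{itemize}
\item We have $n\leq C\zeta^dL^d$.
\item Each electrode contains at least $2n_0$ sites with $1/3<p_i<1/2$, and at
  least $2n_0$ sites with $1/2<p_i<2/3$.
\item We have $|k-k_0|\leq n_0$. Indeed, $k-k_0$ is the difference of two
  independent Poisson variables with the same mean $O(L^d)$.
\end{itemize}

\subsection{Lower bound on the relaxation time}

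Let $F=N_++G$ be a minimizer in~(\ref{defC}), and let $\cE^{(k)}$ be the
Dirichlet form under $\nu_k$. Since $\sum_k\mu(N=k)\cE^{(k)}(F)=\cC$, we have
$\cE^{(k)}(F)\leq\zeta\,\cC$ with probability at least $1-1/\zeta$.

Form $n_0$ disjoint pairs of sites with $p_i\in(1/3,2/3)$, each pair having
one site in each electrode. Let $J$ be the number of pairs that hold exactly
one particle. We have $\mu(J\geq n_0/3)\to1$, so that $\nu_k(J)\geq n_0/6$
with probability tending to one. Condition on the number of particles in each
pair and on all the other occupation numbers. Then $F$ is a constant plus a
sum of $J$ independent Bernoulli variables with parameters in $[1/5,4/5]$.
Hence ${\rm Var}_{\nu_k}(F)\geq cn_0$ and
\[
  t_{\rm rel}\geq\frac{c\,n_0}{\zeta\,\cC}
  \geq\frac{c\,L^2}{\zeta^{\alpha+2}\,\sigma}.
\]
The lower bound now follows from Theorem~\ref{thm1}.

\subsection{A coupling on the complete graph}

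\begin{lmm}\label{meanfield}
Under the conditions listed above, every $F$ that vanishes outside $\{N=k\}$
satisfies
\begin{equation}
  \mu(N=k)\,{\rm Var}_{\nu_k}(F)\leq\frac{324\,n}{n_0^2}
  \sum_{\{i,j\}}\chi_i\chi_j\|\partial_{ij}F\|^2 .
\end{equation}
\end{lmm}
\pf We have to show that the exclusion process with rates $(1-p_i)p_j$, which
is reversible for $\nu_k$, has spectral gap at least $n_0^2/(324n)$. By the
conditions above, every configuration has at least $n_0$ empty sites with
$p>1/3$, and at least $n_0$ occupied sites with $p<2/3$.

Consider two copies that differ only in that the first occupies $i$ and the
second occupies $j$. Jumps that involve neither $i$ nor $j$ are made together.
For every other site $l$, we pair the jumps $i\to l$ and $j\to l$ if $l$ is
empty, and the jumps $l\to j$ and $l\to i$ if $l$ is occupied. Paired jumps
are made together at the smaller of their two rates, and then the copies
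coalesce. All the remaining jumps are made separately. The copies always
coincide or differ at exactly two sites, and this pair of sites changes at
total rate at most $n$.

Call the pair {\em good} if $p_i,p_j\leq2/3$ or $p_i,p_j\geq1/3$. A good pair
coalesces at rate at least $n_0/9$, through the empty sites in the first case
and through the occupied sites in the second. If the pair is not good, say
$p_i<1/3$ and $p_j>2/3$. The particle at $i$ then jumps to a site with $p>1/3$
at rate at least $n_0/9$. After that jump the pair is good or has coalesced.

Let $\epsilon:=n_0/(18n)$. Let $V$ be $0$ after coalescence, $1$ on good pairs
and $1+\epsilon$ on the others. Its drift is at most $-n_0/18$ on good pairs
and at most $-\epsilon n_0/9$ on the others. So the expectation of $V$ decays
at rate at least $\epsilon n_0/18$. Applying the coupling to a non-constant
eigenfunction gives the bound on the gap.\qed

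\subsection{Routing along bridges}

Fix $t$ and $\delta$ as in Section~\ref{bridges}. Cut $\Lambda$ into cubes of
side $w\in[\ln^2L,2\ln^2L]$. A {\em row} is a maximal line of cubes parallel
to a coordinate axis. With probability tending to one:
\begin{itemize}
\item every cube contains at most $C\zeta^dw^d$ sites;
\item every point of $\Lambda$ is within distance $C(\ln L)^{1/d}$ of a site
  of $\Lambda$;
\item every row satisfies the two assumptions of~(\ref{best}).
\end{itemize}
The last point follows from Proposition~\ref{many} and from a high moment
bound for the sums of the $Y_Q$. Given $F$, select in each row its shortest
bridge. It has a relay in every cube of the row.

Two sites $a,b$ of the same cube are joined by a self-avoiding path with at
most $Cw$ steps, each of length at most $C(\ln L)^{1/d}$, that stays within
distance $w$ of the cube. Since $d\geq2$ and $\beta$ is fixed, the
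conductances along this path are at least $L^{-o(1)}$. Lemma~\ref{mpl} with
$K=2\beta$ gives
\begin{equation}
  \|\partial_{ab}F\|^2\leq L^{o(1)}\sum c_{ij}\|\partial_{ij}F\|^2,
  \label{weak}
\end{equation}
where the sum is over the pairs of sites within distance $w$ of the cube.

Given two sites $i$ and $j$, go from the cube of $i$ to that of $j$ by
correcting the coordinates one after the other, along the selected bridges.
This gives a sequence from $i$ to $j$ whose inner terms are relays. It is made
of at most $d$ pieces of bridges and $d+1$ {\em transfers} inside single
cubes. Erase its loops and apply Lemma~\ref{mpl} with $K=\zeta\delta$. We find
that $\chi_i\chi_j\|\partial_{ij}F\|^2$ is at most $Ce^{2\zeta\delta}$ times
the sum of the right hand sides of~(\ref{best}) and~(\ref{weak}) for the rows
and transfers used.

A given row is used by at most $C(\zeta w)^{2d}(L/w)^{d+1}$ pairs $\{i,j\}$. A
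given cube hosts a transfer for at most $C(\zeta w)^{2d}(L/w)^d$ pairs.
Therefore
\[
  \sum_{\{i,j\}}\chi_i\chi_j\|\partial_{ij}F\|^2\leq
  \Big(C\zeta^{2d}e^{\zeta(t+8\delta)}L^{d+2}+L^{d+o(1)}\Big)\cE(F).
\]
If $F$ vanishes outside $\{N=k\}$, then $\cE(F)=\mu(N=k)\cE^{(k)}(F)$.
Lemma~\ref{meanfield} thus gives
$t_{\rm rel}\leq\zeta^Ce^{\zeta(t+8\delta)}L^2$ with probability tending to
one. Since $t>\kappa$ and $\delta>0$ are arbitrary, Theorem~\ref{thm2} is
proved.\qed

\section{Proof of Theorem 3}\label{PT3}

By Section~\ref{scale}, it only remains to prove that $\kappa>\kappa_0$.

\subsection{Interpolating between the two percolations}

Set $t:=\kappa_0$ and keep the sites with $|v|<t$, at intensity $\lambda m$.
Two sites are {\em adjacent} if $h\leq t$. {\em Mark} each site independently
with probability $s$. A walk is {\em open} if each of its sub-walks with no
marked inner site is a $t$-walk. For $s=0$ the open walks are the $t$-walks,
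and for $s=1$ they are the sequences of adjacent sites. Open walks can be
concatenated at a marked site, and a loop based at a marked site can be
erased.

To avoid boundary effects we work on a torus. Add two points $o=(0,0)$ and
$o'=(y,0)$, to be used only as ends of walks. We take $|y|\geq300t$ and the
side of the torus at least $10|y|$. Let $\cA$ be the event that an open walk
joins $o$ to $o'$. It is increasing in the sites and in the marks.

\begin{prp}\label{ag}
There is a constant $C$, independent of $y$ and of the torus, such that
$\partial_\lambda\PP_{\lambda,s}(\cA)\leq C\,\partial_s\PP_{\lambda,s}(\cA)$
for $\lambda\in[1/2,2]$ and $s\in[1/3,2/3]$.
\end{prp}

We first deduce the theorem. Integrating along a segment in the $(\lambda,s)$
plane gives an $\epsilon>0$ such that
\[
  \PP_{1+\epsilon,0}(\cA)\leq\PP_{1+\epsilon,1/3}(\cA)
  \leq\PP_{1-\epsilon,2/3}(\cA)\leq\PP_{1-\epsilon,1}(\cA)\leq Ce^{-c|y|}.
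\]
The last inequality is Proposition~\ref{sharp}. Let the side of the torus tend
to infinity. At intensity $(1+\epsilon)m$ in $\R^d$, the set of $y$ such that
a $t$-walk joins $o$ to $(y,0)$ then has finite expected volume.

Suppose that the $t'$-walks percolate at this intensity for some $t'<t$. With
positive probability, a site within distance $(t-t')/2$ of the origin is
joined by $t'$-walks to arbitrarily distant sites. By Lemma~\ref{basic}(ii),
the set of $y$ above contains the balls of radius $(t-t')/2$ around all of
these sites, a contradiction. Hence
$\kappa\geq(1+\epsilon)^{1/\Delta}\kappa_0$.

\subsection{An obstacle}

\begin{lmm}\label{obstacle}
Let $a,b$ be sites with distinct positions in a ball $B'$ of radius $5t$, at
distance at least $4t$ from its center. There is a finite set $\Sigma$ of
points with positions in $B'$ such that $\Sigma$ and all its small
perturbations satisfy:
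\begin{itemize}
\item[(i)] a sequence of adjacent points leads from $a$ to $b$ through
  $\Sigma$;
\item[(ii)] no site outside $B'$ is adjacent to a point of $\Sigma$;
\item[(iii)] no $t$-walk from $a$ to $b$ with at least two steps has all its
  inner sites in $\Sigma$.
\end{itemize}
\end{lmm}
\pf Within distance $2t$ of the center, choose one segment of length $t/6$ if
$v_av_b<0$. Otherwise choose two such segments, more than $t$ apart. Take a
simple polygonal arc in $B'$ from $x_a$ to $x_b$ that contains these segments.
Removing their interiors leaves disjoint closed sub-arcs. Give them
alternating signs, starting with the sign of $v_a$. The last one then has the
sign of $v_b$.

At each end of a segment, place a point with energy $\pm t/3$. Along each
sub-arc, place very closely spaced points with energy $\pm(t-\gamma)$. In both
cases the sign is that of the sub-arc. Points of the second kind are adjacent
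only to points within distance $\gamma$. If $\gamma$ is small and the spacing
is smaller still, then (i) and (ii) hold. Moreover, inside $\Sigma$ one can
pass from a sub-arc to the next only through the two ends $j,j'$ of a segment,
for which $h(j,j')=5t/6$.

Every step from $j$ or $j'$ has $h>3t/4$. The energies $v_j$ and $v_{j'}$ have
opposite signs and exceed $t/4$ in absolute value. So Lemma~\ref{basic}(iii)
gives (iii). All the inequalities used are strict.\qed

\subsection{Comparing the derivatives}

We use the notation of Section~\ref{sub}, whose formulas also hold for marked
sites. Let $\Pi^*(U)$ be the number of marked sites in $U$ whose unmarking
destroys $\cA$. By the Russo formula, $s\,\partial_s\PP(\cA)$ is the
expectation of their total number.

Tile the torus with cubes $Q$ of diameter between $t/2$ and $t$. Let $B$ and
$B^+$ be the balls of radii $100t$ and $102t$ about the center of $Q$. At most
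one of $o,o'$ lies in $B^+$. All bounds below are uniform in $\lambda$ and
$s$.

\begin{lmm}\label{surgery}
There is an almost surely positive function $q$ of the sites in $B$,
independent of $y$ and of the torus, such that for all $\epsilon>0$
\begin{equation}
  \PP(\cD(Q),\ q\geq\epsilon)\leq\epsilon^{-1}\,\EE\,\Pi^*(B).
\end{equation}
\end{lmm}
\pf On $\cD(Q)$, keep in $B$ only a minimal set $S$ of sites for which $\cA$
holds, and take an open walk from $o$ to $o'$. This walk visits $Q$ and has an
end outside $B^+$. It therefore visits a site $u$ such that $B(x_u,6t)$ is
included in $B$ and contains neither $o$ nor $o'$. Let $a$ and $b$ be the
first and last sites of the walk in $B':=B(x_u,5t)$. They are at distance at
least $4t$ from $u$. Remove all the other sites of $B'$. Since $u$ is removed,
$\cA$ now fails by minimality.

If marking $a$ and $b$ restores $\cA$, we stop. This is the case when $a=b$.
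Otherwise, mark $a$ and $b$ and add a set $\Sigma$ from Lemma~\ref{obstacle}.
If $\Sigma$ is entirely marked, $\cA$ holds by (i). If $\Sigma$ is unmarked,
then by (ii) and (iii) every excursion of an open walk into $\Sigma$ is a loop
at $a$ or at $b$. Such loops can be erased, so $\cA$ fails.

In both cases we have obtained a set of sites in $B$ for which $\cA$ depends
on the marks in $B$. For some choice of these marks, $\Pi^*(B)\geq1$.

Now resample the configuration in $B$. Keep each site with probability $1/2$,
add an independent Poisson process of half the intensity, and draw new marks.
This preserves the law. It realizes the above modification, with any given
marks, with a probability bounded below by a positive number that depends only
on the sites in $B$ and on $(S,u,a,b)$. Let $q$ be the minimum of these
numbers over the finitely many possible choices of $(S,u,a,b)$.\qed

The function $q$ may be very small. The next lemma lets us discard the
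configurations where this happens.

\begin{lmm}\label{absorb}
There is an event ${\cal P}\supset\cD(Q)$, independent of the sites in $B$,
such that $\PP({\cal P})\leq C\,\EE\,\Pi(B^+)$.
\end{lmm}
\pf Let ${\cal P}$ be the intersection of the following two events. First,
$\cA$ fails once the sites of $B^+$ are removed. Second, each of $o,o'$ that
lies outside $B^+$ starts an open walk whose last site, and no other, is a
site of the process in $B^+$. Call this last site an {\em entry}. Entries lie
outside $B$, so ${\cal P}$ is independent of the sites in $B$. Clearly
$\cD(Q)\subset{\cal P}$.

Condition on the configuration outside $B^+$. Being an entry does not depend
on the mark, and is preserved when the energy is halved. Halve the energies of
all the sites in $B^+$ and keep each site with probability $s2^{-\alpha-1}$.
The result has the law of the marked sites of $B^+$ with $|v|<t/2$. At most
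two entries are needed. So, at the cost of a factor $(s2^{-\alpha-1})^2$ in
probability, we may require the entries to be marked and to satisfy $|v|<t/2$.

By the Harris inequality, at the cost of another constant factor, we may also
require every point of $B^+$ to be within distance $t/8$ of a marked site of
$B^+$ with $|v|\leq t/8$. These sites connect the entries to each other, and
to $o$ or $o'$ if it lies in $B^+$. Then $\cD(B^+)$ occurs. Hence
$\PP({\cal P})\leq C\,\PP(\cD(B^+))$, and we conclude by~(\ref{russo}).\qed

\noindent{\bf Proof of Proposition~\ref{ag}:}
Let $n_Q$ be the number of sites in $Q$, so that
$\Pi(Q)\leq n_Q{\bf 1}_{\cD(Q)}$. Let ${\cal N}_\epsilon$ be the event that
$q<\epsilon$ or $n_Q>1/\epsilon$. It depends only on the sites in $B$. By
Lemmas~\ref{surgery} and~\ref{absorb},
\[
  \EE\,\Pi(Q)\leq C\,\EE[n_Q;{\cal N}_\epsilon]\,\EE\,\Pi(B^+)
  +\epsilon^{-2}\,\EE\,\Pi^*(B).
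\]
By dominated convergence, $\EE[n_Q;{\cal N}_\epsilon]\to0$ as $\epsilon\to0$,
uniformly in $\lambda\in[1/2,2]$. Sum over $Q$. The balls have bounded
overlap, so for $\epsilon$ small enough we get
\[
  \lambda\,\partial_\lambda\PP(\cA)\leq\frac12\,\lambda\,\partial_\lambda\PP(\cA)
  +C\epsilon^{-2}\,s\,\partial_s\PP(\cA).
\]
All these terms are finite on the torus. This proves the proposition, and with
it Theorem~\ref{thm3}.\qed

\begin{thebibliography}{99}
\bibitem{ACCFR} M. Aizenman, J. T. Chayes, L. Chayes, J. Fr\"ohlich, L. Russo,
  On a sharp transition from area law to perimeter law in a system of random
  surfaces, {\em Comm. Math. Phys.} 92 (1983).
\bibitem{AG} M. Aizenman, G. Grimmett, Strict monotonicity for critical points
  in percolation and ferromagnetic models, {\em J. Stat. Phys.} 63 (1991).
\bibitem{AHL} V. Ambegaokar, B. I. Halperin, J. S. Langer, Hopping
  conductivity in disordered systems, {\em Phys. Rev. B} 4 (1971).
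\bibitem{Ca} P. Caputo, Spectral gap inequalities in product spaces with
  conservation laws, {\em Adv. Stud. Pure Math.} 39 (2004).
\bibitem{CF} P. Caputo, A. Faggionato, Isoperimetric inequalities and mixing
  time for a random walk on a random point process, {\em Ann. Appl. Probab.}
  17 (2007).
\bibitem{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition
  for random-cluster and Potts models via decision trees, {\em Ann. of Math.}
  189 (2019).
\bibitem{DRT2} H. Duminil-Copin, A. Raoufi, V. Tassion, Exponential decay of
  connection probabilities for subcritical Voronoi percolation in $\R^d$,
  {\em Probab. Theory Related Fields} 173 (2019).
\bibitem{Fa} A. Faggionato, Mott's law for the Miller--Abrahams random
  resistor network and for Mott's random walk, preprint (2023).
\bibitem{FH} A. Faggionato, I. Hartarsky, Crossings and diffusion in Poisson
  driven marked random connection models, preprint (2025).
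\bibitem{FMar} A. Faggionato, F. Martinelli, Hydrodynamic limit of a
  disordered lattice gas, {\em Probab. Theory Related Fields} 127 (2003).
\bibitem{FMat} A. Faggionato, P. Mathieu, Mott law as upper bound for a random
  walk in a random environment, {\em Comm. Math. Phys.} 281 (2008).
\bibitem{FM1} A. Faggionato, H. A. Mimun, Connection probabilities in Poisson
  random graphs with uniformly bounded edges, {\em ALEA} 16 (2019).
\bibitem{FM2} A. Faggionato, H. A. Mimun, Left-right crossings in the
  Miller--Abrahams random resistor network and in generalized Boolean models,
  {\em Stochastic Process. Appl.} 137 (2021).
\bibitem{FSS} A. Faggionato, H. Schulz-Baldes, D. Spehner, Mott law as lower
  bound for a random walk in a random environment, {\em Comm. Math. Phys.} 263
  (2006).
\bibitem{GR} A. Gaudilli\`ere, J. Reygner, Sampling the Fermi statistics and
  other conditional product measures, arXiv:0911.4565.
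\bibitem{GM} G. Grimmett, J. Marstrand, The supercritical phase of percolation
  is well behaved, {\em Proc. Roy. Soc. London A} 430 (1990).
\bibitem{LP} G. Last, M. Penrose, {\em Lectures on the Poisson Process},
  Cambridge University Press (2017).
\bibitem{MA} A. Miller, E. Abrahams, Impurity conduction at low
  concentrations, {\em Phys. Rev.} 120 (1960).
\bibitem{Mo} N. F. Mott, Conduction in non-crystalline materials III,
  {\em Philos. Mag.} 19 (1969).
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm, R. Servedio, Every decision
  tree has an influential variable, {\em Proc. 46th FOCS} (2005).
\bibitem{Qu} J. Quastel, Bulk diffusion in a system with site disorder,
  {\em Ann. Probab.} 34 (2006).
\bibitem{Ri} P. M. Richards, Theory of one-dimensional hopping conductivity
  and diffusion, {\em Phys. Rev. B} 16 (1977).
\bibitem{SB} A. V. Shumilin, Y. M. Beltukov, System of correlation kinetic
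  equations and the generalized equivalent circuit for hopping transport,
  {\em Phys. Rev. B} 100 (2019).
\end{thebibliography}

\end{document}
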